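\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{theorem}
\usepackage{url}
\usepackage{hyperref}

\theoremstyle{change}
\theorembodyfont{\sl}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{Definition}[subsection]{Definition}
\newtheorem{Remark}[subsection]{Remark}

\newenvironment{prf}[1]{\trivlist
\item[\hskip\labelsep{\bf #1\hspace*{.3em}}]}{~\hspace{\fill}~$\square$\endtrivlist}
\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}

\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\Fbar}{\ol{\F}}
\newcommand{\Qbar}{\ol{\Q}}
\newcommand{\Zbar}{\ol{\Z}}
\newcommand{\sQ}{{}^*\Qbar}
\newcommand{\calA}{\mathcal A}
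\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calT}{\mathcal T}
\newcommand{\calX}{\mathcal X}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\go}{\mathfrak{go}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sconn}{\mathrm{sc}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\eps}{\varepsilon}

\title{The Andr\'e--Oort conjecture in arithmetic pencils for $A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Richard's horizontal Andr\'e--Oort conjecture for the moduli
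scheme $A_g$ over $\Z$, for all $g$ and all reduction types, for
CM-points whose ramification index at the prime $p$ of reduction
is~$o(p)$. The proof relies on the zero-free half-plane for Hecke
$L$-functions and on the Hodge conjecture for CM abelian varieties, both
obtained in recent preprints. We also show that without the bound on the
ramification the conjecture is false.
\end{abstract}

\section{Introduction}

\begin{Definition}
Let $A_g$ be the coarse moduli scheme over $\Z$ of principally polarised
abelian varieties of dimension~$g$, with a fixed immersion in a
projective space. A \emph{special subvariety} of $A_{g,\Q}$ is the image
of a special subvariety of~$A_{g,\Qbar}$. A \emph{CM-point} is a special
subvariety of dimension~$0$.

The \emph{reduction} $S_p$ of a special subvariety $S$ at a prime $p$ is
the reduced fibre above $p$ of its closure in~$A_g$. Thus the reduction
of a CM-point $s$ is that of a whole Galois orbit. We write $e_p(s)$ for
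the largest ramification index of a prime above $p$ in the residue field
of~$s$.
\end{Definition}

Edixhoven and Richard \cite{ER} took these reductions as the special
points of characteristic~$p$, and proved, under GRH, an Andr\'e--Oort
theorem for them in the product of $2$ modular curves. Richard
\cite[\S2.1]{Richard} then let $p$ vary. His ``horizontal'' conjecture,
for~$A_g$, is that the conclusion of Theorem~\ref{thm:main} holds
whenever $p_n\to\infty$. He proved it for the modular curve, and we know
of no other case in the literature. The analogue for torsion points of
abelian schemes is proved in~\cite{BRU}. A different mod $p$ problem,
about special subvarieties of positive dimension in the ordinary locus,
is studied in~\cite{Jiang}.

We use the following two statements.
\begin{itemize}
\item[(Z)] There is a $\theta<1$ such that no $L$-function of a Hecke
character of finite order of a number field has a zero with real part
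$>\theta$.
\item[(H)] On a complex abelian variety with CM, every rational Hodge
class is algebraic.
\end{itemize}
Statement (Z), with $\theta=7/8$, is contained in the main theorem of
Liu~\cite{Liu}, which builds on \cite{QRH} and on work of Cureton and
Thorner. Statement (H) is \cite[Thm.~1.1]{HodgeCM}. Granting these
results, the theorems below are unconditional. We display (Z) and (H) as
hypotheses because the sources are recent preprints. Note that (Z)
follows from GRH. For $g\leq3$ we do not need~(H), see
Remark~\ref{rem:last}.

\begin{Theorem}\label{thm:main}
Assume {\rm(Z)} and {\rm(H)}. Let $(s_n)$ be a sequence of CM-points of
$A_{g,\Q}$ and $(p_n)$ a sequence of primes with
$e_{p_n}(s_n)/p_n\to0$. Then the Zariski closure in $A_g$ of the union of
the reductions $(s_n)_{p_n}$ is the union of finitely many of these
reductions and of the closures of finitely many special subvarieties.
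\end{Theorem}

This follows from an Andr\'e--Oort theorem in large characteristic, in
which the subvariety need not come from characteristic zero.

\begin{Theorem}\label{thm:uniform}
Assume {\rm(Z)} and {\rm(H)}. For all $g$ and $d$ there are a $\delta>0$
and a finite set $\mathcal S$ of special subvarieties of $A_{g,\Q}$ with
the following property. Let $p$ be a prime, let
$V\subset A_{g,\Fbar_p}$ be a closed subset defined by forms of degree at
most~$d$, and let $s$ be a CM-point with $e_p(s)\leq\delta p$ and
$s_p(\Fbar_p)\subset V$. Then there is an $S$ in $\mathcal S$ with
$s\in S$ and $S_p(\Fbar_p)\subset V$.
\end{Theorem}

The condition on $e_p$ has the right order of magnitude, and the
conjecture as originally stated is false. The proof of this uses neither
(Z) nor~(H).

\begin{Theorem}\label{thm:counter}
Let $E$ be the elliptic curve $y^2=x(x-1)(x-3)$, which has no CM. For
infinitely many primes $p$ there is a CM-point $s$ of $A_{2,\Q}$ with
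$e_p(s)\leq(p+1)/2$ whose reduction $s_p$ is the single point
$E_{\F_p}\times E_{\F_p}$.
\end{Theorem}

\begin{Remark}
If the centre of the endomorphism ring of $s$ is maximal at~$p$, then
$e_p(s)\leq2^gg!$ by the theory of complex multiplication. For such
points Theorem~\ref{thm:main} only asks that $p_n\to\infty$. Nothing is
assumed about the Newton polygon, or about the size of $p$ compared with
the discriminant of~$s$. Taking $p$ very large for each~$s$, one sees
that Theorem~\ref{thm:uniform} contains the Andr\'e--Oort conjecture
for~$A_g$, a theorem of Tsimerman~\cite{Tsimerman}.
\end{Remark}

As in~\cite{ER}, we intersect $V$ with Hecke translates coming from small
split primes. This can only work if the reduction has more points than
some power of the logarithm of the discriminant, and a supersingular
reduction may have far fewer. The main new step, in~\S\ref{sec:descent},
replaces the Galois orbit by an orbit of another torus, of much smaller
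discriminant, that acts in characteristic~$p$. The intersections are
treated in~\S\ref{sec:hecke}. In \S\ref{sec:lift} we return to
characteristic zero, and only there does the ramification matter.

\section{Some facts on lattices and heights}\label{sec:lattices}

We will argue with a sequence of counterexamples, indexed by~$n$. Fix a
non-principal ultrafilter on the set of indices. Until the end of
\S\ref{sec:proof}, objects depend on $n$ unless they are called
\emph{fixed} or \emph{constant}, and assertions are meant for almost
all~$n$. The word ``bounded'' and the symbols $O$, $o$, $\ll$,
$\to\infty$ refer to the ultrafilter. The integer $g$ is fixed and $p$ is
a prime with $p\to\infty$. An estimate that holds for every choice of an
auxiliary object is uniform in it, since we can make the worst choice for
each~$n$. For $M,D\geq2$, either $D\leq M^{O(1)}$ or $M=D^{o(1)}$. A
subset of a probability space is \emph{substantial} if its measure is
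not~$o(1)$.

A variety over $\Qbar$ of bounded degree, in a space of bounded
dimension, is the same as a variety over the ultrapower $\sQ$ of~$\Qbar$.
For $M\geq2$, the algebraic numbers of bounded degree and of
multiplicative height $M^{O(1)}$ form an algebraically closed subfield
$\sQ_M$ of~$\sQ$.

Let $U$ be a $\Q$-vector space of bounded dimension with a positive
definite symmetric bilinear form, and $\Lambda\subset U$ a lattice on
which the form is integral. The discriminant of a subspace $U'$ is the
Gram determinant of $U'\cap\Lambda$. It is a positive integer, and
\[
\disc(U_1\cap U_2)\disc(U_1+U_2)\leq\disc(U_1)\disc(U_2).
\]
Coordinates are always taken in a Minkowski reduced basis.

Let $\GO(U)$ be the group of similitudes, $\nu$ its multiplier, and
$\dagger$ the adjoint. For $h$ in $\GO(U)(\A_f)$ we give the lattice
$h\Lambda$ the form divided by the positive rational generator of
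$\nu(h)\widehat\Z$. It is then integral, with the same discriminant
as~$\Lambda$. Let $K$ be the group of $h$ that preserve $\Lambda$ and act
trivially on $\Lambda/3\Lambda$.

By an \emph{admissible group} we mean a connected $\Q$-subgroup $H$ of
$\GO(U)$, of bounded degree, that contains the scalars. It is reductive,
as the form is definite. We put
\[
Y_H=H(\Q)\backslash H(\A_f)/K_H,\qquad K_H=K\cap H(\A_f).
\]
By Minkowski's lemma $H(\Q)$ acts freely on $H(\A_f)/K_H$, so Haar measure
induces the uniform measure on the finite set~$Y_H$.

For a subspace $\fs$ of the Lie algebra $\go(U)$, the \emph{height}
$\hgt(\fs)=\hgt(\fs,\Lambda)$ is the covolume of $\fs\cap\End(\Lambda)$
for the form $\Tr(\xi\eta^\dagger)$. We put $\hgt(H)=\hgt(\Lie H)$.

\begin{Lemma}\label{lem:height}
\begin{enumerate}
\item If $h\in\GO(U)(\A_f)$ normalises $\fs$, then
$\hgt(\fs,h\Lambda)=\hgt(\fs,\Lambda)$. If $h$ preserves a subspace
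of~$U$, that subspace has the same discriminant for $h\Lambda$ as
for~$\Lambda$.
\item The space $\fs$ is spanned by elements of $\End(\Lambda)$ of length
$O(\hgt(\fs))$. There are at most $M^{O(1)}$ subspaces of height at
most~$M$.
\item Let $\disc\Lambda\leq M^{O(1)}$. An admissible group has height
$M^{O(1)}$ if and only if it is defined over~$\sQ_M$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Conjugation by $h$ is an isometry of $\fs$ at each prime, so it has
determinant $\pm1$. On a stable subspace of~$U$, $h$ is a similitude with
multiplier~$\nu(h)$. This gives~1. A non-zero element of
$\go(U)\cap\End(\Lambda)$ is a normal operator whose eigenvalues are
algebraic integers, so its length is at least~$1$. Now 2 follows from
Minkowski's second theorem. In~3, the length of a matrix and its largest
entry agree up to a factor~$M^{O(1)}$, and a connected group has the same
field of definition as its Lie algebra.
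\end{proof}

\begin{Lemma}\label{lem:small}
Let $H$ be admissible, with $\hgt(H)\leq M$ and $\disc\Lambda\leq M$.
\begin{enumerate}
\item Every admissible normal subgroup of $H$ has height $M^{O(1)}$.
\item There is a positive integer of size $M^{O(1)}$ such that, for
$\ell$ not dividing it, the closure of $H$ in
$\GL(\Lambda\otimes\Z_\ell)$ is reductive over~$\Z_\ell$.
\item $\#Y_H\leq M^{O(1)}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The reductive group $H$ is defined over the algebraically closed field
$\sQ_M$. Hence so are its connected normal subgroups, and $H$ is
conjugate over $\sQ_M$ to a fixed group over~$\Qbar$. Inverting the bad
primes of that group and the denominators of the conjugating matrix and
its inverse gives~2.

As $H$ is reductive and contains the scalars, it is the stabiliser in
$\GL(U)$ of a basis $(w_i)$ of its commutant in $\End(U^{\otimes m})$,
for some bounded~$m$. We can take the $w_i$ integral for $\Lambda$ and of
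length~$M^{O(1)}$. For $h\in H(\A_f)$ they are integral for $h\Lambda$
too. Choose a reduced basis of~$h\Lambda$, and record the matrices of the
$w_i$ and of $h\colon\Lambda/3\Lambda\to h\Lambda/3h\Lambda$. There are
$M^{O(1)}$ possible records. If $h$ and $h'$ have the same record, the
linear map $\gamma$ matching the two bases lies in $H(\Q)$, and
$h'^{-1}\gamma h$ lies in~$K$.
\end{proof}

\section{Some facts about torus orbits}\label{sec:tori}

\begin{Definition}
A \emph{toric pair} $(T,\mu)$ consists of a $\Q$-torus $T\subset\GO(U)$
and a cocharacter $\mu$ of $T_{\Qbar}$, such that the weights of $\mu$ on
$U$ are bounded, $\nu\circ\mu\neq1$, and the Galois conjugates of $\mu$
generate~$T$. Let $L$ be the splitting field of~$T$. For a finite id\`ele
$u$ of $L$ we put $t_u=N_{L/\Q}(\mu(u))\in T(\A_f)$.

For an admissible $I\supset T$ and $h\in I(\A_f)$, the map
$u\mapsto[t_uh]\in Y_I$ factors through a ray class group of~$L$. The
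image of the uniform measure is the \emph{packet of $T$ through~$h$}.
\end{Definition}

The degree of $L$ is bounded, since its Galois group acts faithfully on
the weights of $T$ in~$U$. The torus $T$ is admissible: $\mu\ol\mu$ is a
non-trivial real cocharacter of $\GO(U)$, hence scalar. Replacing
$\Lambda$ by $h\Lambda$, we assume in this section that $h=1$.

Let $D\geq\hgt(T)$, with $D\to\infty$. By Lemma~\ref{lem:height} there is
a $\xi$ in $\Lie T\cap\End(\Lambda)$ of length $O(D)$ that separates the
weights of~$T$. Its eigenvalues generate~$L$, so
$|\disc L|\leq D^{O(1)}$. The projectors on the weight spaces have
denominators dividing the discriminant of the minimal polynomial
of~$\xi$. Let $b\leq D^{O(1)}$ be a positive multiple of $3$ times that
discriminant. Then $t_u\in K$ for every unit id\`ele $u\equiv1\bmod b$,
and $\mu$ is integral away from~$b$. So the packet is parametrised by the
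ray class group $\Cl$ of modulus~$b$, whose order is at most $D^{O(1)}$.

Let $\calP$ be the set of primes $\fl$ of $L$ that lie over a completely
split prime $\ell\nmid bp$, and $J$ the free abelian group on~$\calP$. We
view $\fl$ as the id\`ele that is $\ell$ at $\fl$ and $1$ elsewhere. Then
$t_\fl=\mu(\ell)$, where $\mu$ is defined over $L_\fl=\Q_\ell$. For
$u=\prod\fl^{n_\fl}$ we put $|u|=\prod\ell^{|n_\fl|}$. On every lattice
$t_v\Lambda$, the elements $t_u^{\pm1}$ have denominators dividing a
bounded power of~$|u|$.

For $B\subset\Cl$, $a\in\Cl$ and $X\geq2$, let $P_{B,X}(a)$ be the
probability that $\fl a\in B$, when $\fl\in\calP$ with $X<\ell\leq2X$ is
chosen with weight $\log\ell$. The next lemma is our only use of~(Z). It
is the usual expansion property of class groups under GRH,
see~\cite{JMV}.

\begin{Lemma}\label{lem:expand}
There are constants $C_0$ and $\kappa>0$ such that for
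$X\geq(\log D)^{C_0}$ the total weight of these $\fl$ is $(1+o(1))X$, and
such that, for $B$ of density $\beta$, the mean of $(P_{B,X}-\beta)^2$ on
$\Cl$ is at most~$X^{-\kappa}$. In particular $J\to\Cl$ is surjective.
\end{Lemma}
\begin{proof}
We may take $\theta\geq1/2$. For a character $\chi$ of~$\Cl$, the
explicit formula \cite[Ch.~5]{IK} and (Z) show that the sum of
$\chi(\fl)\log\ell$ over these $\fl$ is
$\delta_\chi X+O(X^\theta\log^2(DX))$, where $\delta_\chi$ is $1$ for
trivial $\chi$ and $0$ otherwise. Prime powers and primes outside $\calP$
are absorbed in the error term. Now apply Parseval's identity.
\end{proof}

\begin{Lemma}\label{lem:loop}
Let $B\subset\Cl$ have density $\beta>0$. There are $u_0,\ldots,u_q$
in~$J$, with classes in~$B$, such that
\[
|u_i/u_{i-1}|\leq(\beta^{-1}\log D)^{C_1},\qquad
t_{u_q}=\alpha\,t_{u_0}k,
\]
where $k\in K_T$ and $\alpha\in T(\Q)$ generates a Zariski dense subgroup
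of~$T$. The constant $C_1$ does not depend on~$B$.
\end{Lemma}
\begin{proof}
Let $q$ be minimal with $2^q>\#\Cl$. Choose $\fl_1,\ldots,\fl_q$ in
$\calP$ over distinct primes $\ell_i\leq(\log D)^{O(1)}$. Two subsets of
them have the same product in~$\Cl$. So some $v=\prod\fl_i^{\eps_i}\neq1$,
with $\eps_i\in\{0,\pm1\}$, has trivial class, and $t_v=\alpha k$ with
$\alpha\in T(\Q)$ and $k\in K_T$. Take $i$ with $\eps_i\neq0$. A character
of $T$ that kills $\alpha$ is orthogonal to~$\mu$, as we see from the
valuation at~$\fl_i$. The set of these characters is Galois stable, so
they are orthogonal to all conjugates of $\mu$ and hence trivial.

Let $1=v_0,\ldots,v_q=v$ be the partial products. By
Lemma~\ref{lem:expand} there is an $X\leq(\beta^{-1}\log D)^{O(1)}$ for
which the zero set of $P_{B,X}$ has density less than $1/(q+1)$. Hence
there is a $u\in J$ with $P_{B,X}(uv_i)>0$ for all~$i$. Choose
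$\fm_i\in\calP$ with $|\fm_i|\leq2X$ and $\fm_q=\fm_0$ such that
$u_i=uv_i\fm_i$ has its class in~$B$.
\end{proof}

\section{The determinant method and property $(\tau)$}\label{sec:descent}

A cocharacter of a reductive group is \emph{minuscule} if its weights on
the Lie algebra are in $\{-1,0,1\}$.

\begin{Theorem}\label{thm:descent}
Assume {\rm(Z)}. Let $I$ be admissible, and let $M\to\infty$ be at least
$\hgt(I)$ and $\disc\Lambda$. Let $(T,\mu)$ be a toric pair in~$I$, with
$\mu$ minuscule in~$I$. Let $\Omega\subset Y_I$ be substantial for the
packet of $T$ through~$1$. Then there are an admissible $H$ with
$T\subset H\subset I$, an $h\in H(\A_f^p)$, and a toric pair $(T',\mu')$
in $H$ with $\mu'$ geometrically conjugate to~$\mu$, such that:
\begin{enumerate}
\item $\hgt(T',h\Lambda)\leq M^{O(1)}$;
\item $\Omega$ is substantial for the packet of $T'$ through~$h$;
\item every Lie subalgebra $\fs\subset\go(U)$ with $\Lie T'\subset\fs$
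and $\hgt(\fs,h\Lambda)\leq M$ contains $\Lie H$.
\end{enumerate}
\end{Theorem}

Put $D=\hgt(T)$. If $D\leq M^{O(1)}$ we take $H=T'=T$ and $h=1$. So we
assume that $M=D^{o(1)}$. Let $H$ be of minimal dimension among the
admissible groups between $T$ and $I$ of height~$D^{o(1)}$. The normal
closure of $T$ in $H$ is a product of boundedly many conjugates of~$T$,
so it is admissible. By Lemma~\ref{lem:small} it equals~$H$. As
$H\neq T$, the cocharacter $\mu$ is not central in~$H$. Write $Y=Y_H$;
then $\#Y=D^{o(1)}$. We choose $b$ so that $H$ is reductive over
$\Z_\ell$ for $\ell\nmid b$.

Let $f$ be the increasing filtration of $U_L$ by the weights of~$\mu$, and
$F$ its orbit under~$H$. This is a flag variety over~$L$, of dimension
$d\geq1$. We embed it in a projective space by Pl\"ucker and Segre
coordinates. Choose a representative $h_z$ of each $z\in Y$, and write,
for $u\in J$,
\[
t_u=\gamma_uh_{z_u}k_u\quad(\gamma_u\in H(\Q),\ k_u\in K_H),\qquad
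f_u=\gamma_u^{-1}f\in F(L).
\]
The element $\gamma_u$ is unique, and $z_u$ and $f_u$ depend only on the
class of $u$ in~$\Cl$. The torus $\gamma_u^{-1}T\gamma_u$ has height $D$
for $h_{z_u}\Lambda$. Hence, in the coordinates of that lattice, its
weight spaces are defined over~$\sQ_D$, and $f_u$ has height $D^{O(1)}$.

\begin{Lemma}\label{lem:dense}
Let $z\in Y$, and let $B\subset\Cl$ have density $D^{-o(1)}$, with
$z_a=z$ for all $a\in B$. A form of degree $D^{o(1)}$ that vanishes at
all $f_a$ with $a\in B$ vanishes on~$F$.
\end{Lemma}
\begin{proof}
Consider the irreducible subvarieties $W$ of $F_{\Qbar}$ of degree
$D^{o(1)}$ for which the set $B_W=\{a\in B:f_a\in W\}$ has density
$D^{-o(1)}$. Take one of minimal dimension. By B\'ezout's theorem it
suffices to show that $W=F$.

Let $\beta$ be the density of $B_W$, and $X=(\beta^{-1}\log D)^C$ with $C$
a large constant. Let $\Gamma'$ be the set of $\gamma\in H(\Q)$ such that
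$\gamma^{\pm1}$ have a common denominator at most $X$ on~$h_z\Lambda$.
These are similitudes with multiplier at most~$X^2$. So their entries
have height $D^{o(1)}$, and $\#\Gamma'=D^{o(1)}$. Let $\Gamma$ be the set
of $\gamma\in\Gamma'$ with $\gamma W=W$. By B\'ezout's theorem and the
minimality of~$W$, the $a\in B$ with $f_a\in W\cap\gamma W$ for some
$\gamma\in\Gamma'-\Gamma$ have density at most $D^{-\delta}$, for a
constant $\delta>0$. We remove them from $B_W$ and apply
Lemma~\ref{lem:loop} to what is left.

The element $\gamma=\gamma_{u_{i-1}}^{-1}\gamma_{u_i}$ is in $\Gamma'$ and
sends $f_{u_i}$ to $f_{u_{i-1}}$. So $f_{u_{i-1}}$ is in $W\cap\gamma W$,
and therefore $\gamma\in\Gamma$. As $\gamma_{u_q}=\alpha\gamma_{u_0}$, the
group $\langle\Gamma\rangle$ contains
$\gamma_{u_0}^{-1}\alpha\gamma_{u_0}$. Hence every algebraic group
containing $\Gamma$ contains $T_0=\gamma_{u_0}^{-1}T\gamma_{u_0}$.

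Let $G$ be the smallest algebraic subgroup of $H$ over $\sQ$ that contains
all elements of~$\Gamma$. It is a $\Q$-group of bounded degree, and it is
defined over~$\sQ_{XM}$. So its identity component $G^0$ is admissible,
of height $D^{o(1)}$ for~$h_z\Lambda$. The group
$\gamma_{u_0}G^0\gamma_{u_0}^{-1}$ contains $T$ and has that same height
for $t_{u_0}\Lambda$, hence for~$\Lambda$. By the minimality of $H$ we get
$G=H$.

Let $G_1$ be generated by the conjugates of $T_0$
under~$\langle\Gamma\rangle$. It stabilises~$W$. It is a product of
boundedly many conjugates of~$T_0$, so it has bounded degree, and so has
its normaliser. That normaliser contains~$\Gamma$, hence $G=H$. Thus
$G_1$ is normal in $H$ and contains~$T$, so $G_1=H$ and $W=F$.
\end{proof}

Let $H^\sconn$ be the simply connected cover of the derived group of~$H$,
and $H^+$ the image of $H^\sconn(\A_f)$ in $H(\A_f)$. Then
$\Pi=H(\A_f)/H(\Q)H^+K_H$ is a finite abelian group, and the fibres of
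$Y\to\Pi$ all have the same size.

For $\fl\in\calP$, let $K_\ell=H(\Z_\ell)$ be the component of $K_H$
at~$\ell$. The variety $F$ extends to a flag scheme over~$\Z_\ell$.
Because $\mu$ is minuscule, $K_\ell\cap t_\fl K_\ell t_\fl^{-1}$ is the
stabiliser of $f$ modulo~$\ell$. Thus the cosets $kt_\fl K_\ell$, for
$k\in K_\ell$, correspond bijectively to the points $kf$ of~$F(\F_\ell)$.

\begin{Lemma}\label{lem:tau}
There is a constant $\kappa'>0$ with the following property. Let
$\Omega\subset Y$ have density at most $\eps$ in every fibre of
$Y\to\Pi$. For $z\in Y$ and $\fl\in\calP$, the proportion of
$k\in K_\ell$ with $[h_zkt_\fl]\in\Omega$ is at most
$\eps+O(\ell^{-\kappa'}(\#Y)^{1/2})$.
\end{Lemma}
\begin{proof}
We use property $(\tau)$ in its uniform form (\cite{Clozel},
\cite[\S4]{EMMV}). Let $G$ be a simply connected, absolutely almost
simple group over a number field~$E$, and $K_v$ a hyperspecial subgroup
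at a place $v\mid\ell$. Then a tensor power of
$L^2_0(G(E)\backslash G(\A_E))$, of order bounded in terms of $\dim G$, is
tempered for~$G(E_v)$. Consequently the matrix coefficients of
$K_v$-fixed unit vectors are $O(\ell^{-2\kappa'})$ outside~$K_v$, with
constants that depend only on $\dim G$. We may assume $\kappa'\leq1/2$.

Put $t=t_\fl$, and let $(\calT\varphi)(h)$ be the mean of $\varphi(hkt)$
over $k\in K_\ell$. We must bound $(\calT1_\Omega)(z)$. Let $H_j$ be the
$\Q$-simple factors of~$H^\sconn$. In $L^2(H(\Q)\backslash H(\A_f))$ the
projectors on the $H_j(\A_f)$-invariants commute with $H(\A_f)$ and with
each other. So $1_\Omega=\varphi_0+\sum_j\varphi_j$, an orthogonal sum of
functions on~$Y$, where $\varphi_0\leq\eps$ is the mean on the fibres and
$\varphi_j$ is orthogonal to the $H_j(\A_f)$-invariants. It suffices to
show that $\|\calT\varphi_j\|\ll\ell^{-\kappa'}\|\varphi_j\|$.

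Write $H_j=\mathrm{Res}_{E/\Q}G$. As $H$ is the normal closure of~$T$,
there is a $v\mid\ell$ such that $\mu$ acts non-trivially on~$G_{E_v}$.
Now $\|\calT\varphi_j\|^2$ is the mean of
$\langle t^{-1}kt\,\varphi_j,\varphi_j\rangle$ over $k\in K_\ell$. We may
let $k$ range over $H^\sconn(\Z_\ell)$ instead, as this group is
transitive on~$F(\F_\ell)$. The $v$-component of $t^{-1}kt$ lies in $K_v$
only if $k_v$ reduces into a given proper parabolic subgroup, which has
probability at most~$1/\ell$. The other components commute with~$K_v$. On
each orbit of $H_j(\A_f)$, the function $\varphi_j$ gives an element of
$L^2_0(G(E)\backslash G(\A_E))$. So the bound above applies to all
other~$k$.
\end{proof}

Let $\Pi_T$ be the image of $J$ in~$\Pi$, and $Y'$ its inverse image
in~$Y$. The next proof uses the global determinant method of Heath-Brown
and Salberger \cite{HB,Salberger}. The principle behind it, that a set
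occupying few residue classes modulo many primes lies on a hypersurface
of small degree, is that of the inverse sieve; see~\cite{Walsh}.

\begin{Lemma}\label{lem:sieve}
If $\Omega\subset Y'$ is substantial for the packet of $T$ through~$1$,
then it is substantial for the uniform measure on~$Y'$.
\end{Lemma}
\begin{proof}
Suppose that $\Omega$ has density $\eps^2=o(1)$ in~$Y'$. The packet is
uniformly distributed over the fibres of $Y'\to\Pi_T$. Removing a set of
packet measure at most~$\eps$, we may assume that $\Omega$ has density at
most $\eps$ in every fibre. Let $B_0=\{a\in\Cl:z_a\in\Omega\}$, of density
$\beta\gg1$. By Lemma~\ref{lem:expand}, all $a$ outside a set of density
$o(1)$ satisfy
\[
P_{B_0,X}(a)\geq\beta/2\quad
\text{for every power $X$ of $2$ with $X\geq(\log D)^{C_0}$.}
\]
Among these $a$, choose a set $B$ of density $D^{-o(1)}$ on which $z_a$
takes a single value~$z$. We use the coordinates of~$h_z\Lambda$.

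By Lemma~\ref{lem:dense} there is a constant $\delta>0$ such that, for
$N=\lfloor D^\delta\rfloor$, a form of degree $N$ that vanishes at all
$f_a$ with $a\in B$ vanishes on~$F$. Choose monomials $m_1,\ldots,m_w$ of
degree $N$ that give a basis of the forms of degree $N$ on~$F$; then
$N^d\ll w\ll N^d$. There are $a_1,\ldots,a_w$ in $B$ with
$\det(m_i(f_{a_j}))\neq0$. For $\fl\in\calP$ let $v_\fl\geq0$ be the
valuation of this determinant when the coordinates of each $f_{a_j}$ are
scaled to be primitive at~$\fl$. As the $f_{a_j}$ have height $D^{O(1)}$,
the product formula gives
\[
\sum_{\fl}v_\fl\log\ell\ll wN\log D.\tag{$*$}
\]

We now bound $v_\fl$ from below. On a residue disc of $F(\Z_\ell)$, the
affine coordinates are power series over $\Z_\ell$ in $d$ parameters with
values in~$\ell\Z_\ell$. If $j$ of our points lie in one disc, every
$j\times j$ minor in the corresponding columns therefore has valuation at
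least the sum of the $j$ smallest degrees of monomials in $d$ variables.
This sum is at least $cj^{1+1/d}-j$, for a constant $c>0$. By Laplace
expansion, $v_\fl$ is at least the sum of these contributions over any
set of discs.

Let $X$ be a power of $2$ between $N^{1/2}$ and~$N$, and $X<\ell\leq2X$.
For $u$ with class in $B$ we have $t_{\fl u}=\gamma_uh_zk_ut_\fl$, and
$f_u=h_zk_uf$ in~$F(\Q_\ell)$. By Lemma~\ref{lem:tau}, the $f_{a_j}$ with
$\fl a_j\in B_0$ therefore lie in at most $\eps'\ell^d$ residue discs,
with $\eps'=o(1)$ independent of~$\fl$. Let $\rho_\fl w$ be the number of
these~$j$. By convexity,
\[
v_\fl\geq c\,(\rho_\fl w)^{1+1/d}(\eps'\ell^d)^{-1/d}-w.
\]
The weighted mean of $\rho_\fl$ over $X<\ell\leq2X$ is at least $\beta/2$,
by the choice of~$B$. Using convexity once more,
\[
\sum_{X<\ell\leq2X}v_\fl\log\ell\geq c'\eps'^{-1/d}wN-O(wX)
\gg\eps'^{-1/d}wN,
\]
with a constant $c'>0$. There are $\gg\log D$ values of~$X$. As
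$\eps'=o(1)$, this contradicts~$(*)$.
\end{proof}

\begin{prf}{Proof of Theorem~\ref{thm:descent}}
By Lemma~\ref{lem:sieve}, the inverse image of $\Omega$ is substantial
in~$Y'$. We will cover $Y'$ evenly by pieces of packets of small height.
Let $M_1=\max(M,\hgt(H))$, $\fh=\Lie H$, and $X=M_1^C$ with $C$ a large
constant.

The centraliser in $H$ of a regular $\xi\in\fh$ is a maximal torus. Choose
in it a cocharacter $\mu_\xi$ that is geometrically conjugate to~$\mu$,
compatibly with conjugation by~$H(\Q)$. It defines a toric pair
$(T_\xi,\mu_\xi)$, with field $L_\xi$ and elements~$t_{\xi,u}$. The
id\`eles $u$ of $L_\xi$ for which $t_{\xi,u}$ maps into $\Pi_T$ form a
subgroup $J_\xi$ of bounded index. Indeed, $\mu$ and $\mu_\xi$ define two
morphisms from the id\`ele class group of $LL_\xi$ to~$\Pi$. These agree
at completely split primes, where the two cocharacters are conjugate
under~$H(\Q_\ell)$. So they are equal, and $J_\xi$ contains the principal
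id\`eles and the norms from~$LL_\xi$.

Consider the pairs $(h,\xi)$ with $[h]\in Y'$ and with
$\xi\in\fh\cap\End(h\Lambda)$ regular, of length at most~$X$. Let $\calX$
be their set of classes for the relation
$(h,\xi)\sim(\gamma hk,\gamma\xi\gamma^{-1})$, with $\gamma\in H(\Q)$ and
$k\in K_H$. The lattices $\fh\cap\End(h\Lambda)$ all have the same
covolume, and have bases of length~$O(M_1)$. So the fibres of
$\calX\to Y'$ have the same size up to a factor $1+o(1)$, and the inverse
image of $\Omega$ is substantial in~$\calX$. The set $\calX$ is
partitioned into the orbits $\{(t_{\xi,u}h,\xi):u\in J_\xi\}$.

Call $(h,\xi)$ \emph{degenerate} if some Lie subalgebra $\fs$ with
$\hgt(\fs,h\Lambda)\leq M_1$ contains $\Lie T_\xi$ but not~$\fh$. By
Lemma~\ref{lem:height} this depends only on the orbit. We claim that the
degenerate pairs have density~$o(1)$. For a given $h$ there are
$M_1^{O(1)}$ candidates for~$\fs$; take one. The conjugacy class of the
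differential $d\mu$ is not contained in~$\fs_{\Qbar}$, because $H$ is the
normal closure of~$T$. The pairs $(\eta,\xi)$, with $\eta$ in this class
and $\xi\in\fh$ commuting with~$\eta$, form an irreducible variety of
dimension $\dim\fh$. Those with $\eta\in\fs_{\Qbar}$ form a proper closed
subset. So the $\xi$ with $\Lie T_\xi\subset\fs$ lie on a hypersurface of
bounded degree in~$\fh$, which contains a proportion $O(M_1/X)$ of the
lattice points of length at most~$X$. For $C$ large, the claim follows.

Hence there is a non-degenerate orbit in which the inverse image of
$\Omega$ is substantial. Let $(h,\xi)$ be in it. Every class in $Y'$ is
represented in some $H^+t_u$ with $u\in J$. By weak approximation for
$H^\sconn$ at $p$ we can therefore take $h\in H(\A_f^p)$. Put
$(T',\mu')=(T_\xi,\mu_\xi)$. Property~2 holds because $J_\xi$ has bounded
index. In the coordinates of $h\Lambda$, the centraliser of $\xi$ is
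defined over $\sQ_{M_1}$, hence so is its subtorus~$T'$. Thus
properties 1 and~3 hold with $M_1$ in place of~$M$.

If $M_1\leq M^{O(1)}$, or if $\hgt(T',h\Lambda)\leq M^{O(1)}$, we are done.
Otherwise $M_1=\hgt(H)$, and we repeat the construction with $T'$
and~$h\Lambda$. The new group has height $M_1^{o(1)}$ and contains~$T'$.
So it contains~$H$, and it differs from $H$ because its height is smaller.
The dimension increases, and the process ends after boundedly many steps.
\end{prf}

\section{Intersections of Hecke translates}\label{sec:hecke}

Let $\calA$ be the Siegel moduli scheme of full level $3$ over $\Z[1/3]$,
and $r=g(g+1)/2$ its relative dimension. We embed it in a projective
space by a fixed power of the Hodge line bundle~$\omega$. Choose a
morphism $\Zbar\to\Fbar_p$. The ultraproduct of the fields $\Fbar_p$ then
contains~$\Qbar$, and we identify it with $\C$ over~$\Qbar$. A subvariety
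of $\calA_\C$ is thus the same as a subvariety of $\calA_{\Fbar_p}$ of
bounded degree, and we use one letter for both.

Elements $g_1,\ldots,g_r$ of $\GSp_{2g}(\A_f^p)$ define a \emph{Hecke map}
$\calA'\to\calA^r$ over~$\Fbar_p$. Here $\calA'$ is the moduli scheme of a
sufficiently divisible level prime to~$p$, and the $r$ components are the
finite \'etale maps given by translation by the~$g_i$. The next lemma
takes the place of the classification of Hecke stable curves
in~\cite{ER}. Its point is that $W$ does not depend on the Hecke map.

\begin{Lemma}\label{lem:AS}
Let $Z\subset\calA_\C$ be closed and irreducible. Suppose that the weakly
special subvarieties of positive dimension contained in $Z$ are not
Zariski dense in it. Then there is a closed $W\subsetneq Z^r$ such that,
for every Hecke map, every non-isolated point of the inverse image of
$Z^r$ is mapped into~$W$.
\end{Lemma}
\begin{proof}
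Let $k_0\subset\C$ be a countable algebraically closed field over which $Z$
and the closure of these weakly special subvarieties are defined. Let
$W_1\subset W_2\subset\cdots$ be cofinal among the proper closed subsets
of $Z^r$ defined over~$k_0$. If the lemma fails, then for each $j$ and
almost all $n$ there are a Hecke map, a curve in the inverse image
of~$Z^r$, and a smooth point of that curve that is not mapped into~$W_j$.
Let $j$ tend to infinity slowly with~$n$. We parametrise the formal
neighbourhoods of these points and take the ultraproduct.

This gives a $\C[[t]]$-point of $Z^r$ whose origin $z=(z_i)$ is generic
over~$k_0$. Each of its $r$ components has non-zero derivative, as the
components of a Hecke map are \'etale. The $r$ pull-backs of the de Rham
cohomology of the universal abelian scheme are isomorphic, with their
connections, their Hodge filtrations and, up to scalars, their symplectic
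forms, because this holds for isogenies of degree prime to~$p$. So the
$r$ formal period maps differ by elements of $\GSp_{2g}(\C)$. An analytic
germ that contains a non-constant formal curve has positive dimension.
Hence there is a germ of an analytic curve $c=(c_1,\ldots,c_r)$ in the
$r$th power of the Siegel half-space, lying above $(Z^r,z)$, whose
components are non-constant and are translates of each other by
$\GSp_{2g}(\C)$. Its Zariski closure $\ol c$ has dimension at most~$r$.

Let $Z_c\subset Z^r$ be the Zariski closure of the image of~$c$, and $S$
the smallest weakly special subvariety containing it. Then $S$ is the
image of an orbit of the connected algebraic monodromy group of~$Z_c$.
That group is normal in the generic Mumford--Tate group of $Z_c$
\cite{Andre}, which is that of~$Z^r$ because $z\in Z_c$. So it is a
connected normal subgroup of the $r$th power of the semisimple monodromy
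group of~$Z$, hence a product. Therefore $S=S_1\times\cdots\times S_r$,
with $S_i$ weakly special, of positive dimension, and containing~$z_i$.
As $z_i$ is generic, $S_i$ is not contained in~$Z$. Hence
$\dim Z_c\leq\dim S-r$. But the Ax--Schanuel theorem
\cite[Thm.~1.1]{MPT} says that $\dim\ol c+\dim Z_c\geq\dim S+1$. This is
a contradiction.
\end{proof}

Let $y\in\calA(\Fbar_p)$. We give $\End^0(y)$ the Rosati form
$\Tr(\xi\eta^\dagger)$ and the lattice $\End(y)$. For a $\dagger$-stable
subalgebra~$R$, let $I_R$ be the identity component of the group of
$\xi\in R^\times$ with $\xi^\dagger\xi$ scalar. Acting by left
multiplication on $U=R$, with $\Lambda=R\cap\End(y)$, it is admissible, of
height $(\disc R)^{O(1)}$.

For $h\in I_R(\A_f^p)$, let $h\cdot y$ be the point, isogenous to~$y$,
obtained by applying $h$ to the prime-to-$p$ Tate module and the level
structure. It depends only on the class of $h$ in~$Y_{I_R}$. Indeed, if
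$h'=\gamma hk$ with $h'$ also trivial at~$p$, then $\gamma$ is a
quasi-isogeny of degree prime to~$p$. So a toric pair in $I_R$ gives
points $t_u\cdot y$, for $u\in J$, indexed by a ray class group. Their
distribution does not depend on~$R$.

\begin{Theorem}\label{thm:hecke}
Assume {\rm(Z)}. Let $Z\subset\calA_\C$ be closed, and let $Z^\circ$ be
the complement in $Z$ of the closure of the union of its weakly special
subvarieties of positive dimension. Let $(T,\mu)$ be a toric pair in
$I_{\End^0(y)}$, where $\mu$ has weights $0$ and~$1$. If a substantial
proportion of the $t_u\cdot y$ lie in~$Z^\circ$, then $T\subset I_R$ for a
$\dagger$-stable subalgebra $R$ of bounded discriminant.
\end{Theorem}
\begin{proof}
For each $n$ choose $R$ with $T\subset I_R$ whose discriminant $\Delta$ is
minimal. Suppose that $\Delta\to\infty$. Let $M\geq\Delta$ be a constant
power of $\Delta$ with $M\geq\Delta\hgt(I_R)$. We apply
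Theorem~\ref{thm:descent} to the set of classes of the $h\in I_R(\A_f^p)$
with $h\cdot y\in Z^\circ$, and obtain $H$, $h$ and~$T'$. From now on the
notation of \S\ref{sec:tori} refers to $T'$ and~$h\Lambda$, with $D$ a
constant power of~$M$. Put $y_u=t_uh\cdot y$.

We first show that $a\mapsto y_a$ is constant on a subset of $\Cl$ of
density $(\log M)^{-O(1)}$. Let $Z_1\subset Z$ be closed, irreducible and
of minimal dimension such that the set
$B_0=\{a:y_a\in Z_1\cap Z^\circ\}$ is substantial. We may assume
$\dim Z_1>0$. Lemma~\ref{lem:AS} applies to $Z_1$ and gives~$W$. Choose a
form $\Phi$, of the same constant degree in each of the $r$ sets of
variables, that vanishes on $W$ but not on~$Z_1^r$. After a Veronese
embedding, $\Phi$ is multilinear.

Let $X=(\log D)^{C_0}$. For $a\in B_0$ let $\Sigma_j(a)$ be the linear
span of the points $y_{va}$ with $v\in J$, $|v|\leq(2X)^j$ and
$va\in B_0$. These spaces increase with $j$ and have bounded dimension.
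So there are a bounded $j$ and a substantial $B\subset B_0$ on which
$\Sigma_j=\Sigma_{j+1}$. If $a$ and $\fl a$ are in $B$ and $\ell\leq2X$,
then $\Sigma_j(a)\subset\Sigma_{j+1}(\fl a)=\Sigma_j(\fl a)$, and by
symmetry there is equality. It follows that $\Sigma_j$ is constant on a
substantial $B'\subset B$. For otherwise, grouping its level sets, we
could split $B$ into substantial sets $B_1$ and $B_2$ with $P_{B_2,X}=0$
on~$B_1$, against Lemma~\ref{lem:expand}.

The common value of $\Sigma_j$ on $B'$ contains all $y_a$ with $a\in B'$.
By minimality it contains~$Z_1$. So for each $a\in B'$ there are
$v_1,\ldots,v_r$ with $|v_i|\leq(2X)^j$ such that
$(y_{v_1a},\ldots,y_{v_ra})$ lies in $Z_1^r$ and is not a zero of~$\Phi$.
By Lemma~\ref{lem:AS}, $y_a$ lifts to an isolated point of the inverse
image of $Z_1^r$ under a Hecke map, for which the denominators of the
$g_i^{\pm1}$, and hence the level, are~$X^{O(1)}$. There are $X^{O(1)}$
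such maps. Each component of a Hecke map extends to the minimal
compactifications and pulls $\omega$ back to~$\omega$, and $\omega$ is
ample of degree $X^{O(1)}$ on the compactification of~$\calA'$
\cite{FC}. So the inverse image of $Z_1^r$ is cut out by sections of a
bounded power of~$\omega$, and by B\'ezout's theorem it has $X^{O(1)}$
isolated points. Thus $y_a$ takes $X^{O(1)}$ values on~$B'$, as required.

Apply Lemma~\ref{lem:loop} to the resulting level set. For each $i$ there
is a unique isomorphism from $y'=y_{u_0}$ to~$y_{u_i}$. We view it as an
element $\gamma_i$ of $\End^0(y)$. Then $\gamma_0=1$, $\gamma_q=\alpha$,
and $\gamma_i^\dagger\gamma_i$ is scalar. The elements
$(\gamma_{i-1}^{-1}\gamma_i)^{\pm1}$ have denominators $(\log M)^{O(1)}$
with respect to $\End(y')$, and hence lengths $(\log M)^{O(1)}$. They
generate a $\dagger$-stable algebra~$R'$, which is spanned by products of
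boundedly many of them. So $R'\cap\End(y')$ has discriminant
$(\log M)^{O(1)}$. The algebra $R'$ contains~$\alpha$, hence~$T'$.

The Lie algebra $R'\cap\Lie I_R$ contains $\Lie T'$. Its height for
$t_{u_0}h\Lambda$, hence for~$h\Lambda$, is at most
$\hgt(I_R)(\log M)^{O(1)}\leq M$. By property~3 of
Theorem~\ref{thm:descent}, $R'$ contains $H$, and in particular~$T$. As
$t_{u_0}h$ is in $H(\A_f)$, the orders $R'\cap\End(y)$ and
$R'\cap\End(y')$ have the same discriminant. So
$\Delta\leq(\log\Delta)^{O(1)}$, which is absurd.
\end{proof}

\section{Lifting algebraic classes of bounded length}\label{sec:lift}

In this section we assume (Z) and~(H), and $m\geq1$ is fixed. For
$y\in\calA(\Fbar_p)$, let $\calE(y)$ be the $\Q$-algebra of endomorphisms
of $H_1(y)^{\otimes m}$ that are given by algebraic correspondences. We
need three known facts.

(a) Milne \cite{Milne1,Milne2} proved that (H) implies the Tate conjecture,
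the equality of numerical and homological equivalence, and the Hodge
standard conjecture, for abelian varieties over~$\Fbar_p$. So $\calE(y)$
is the same for $\ell$-adic and for crystalline homology, traces are
rational and independent of the theory, $\calE(y)\otimes\Q_\ell$ acts
faithfully on $V_\ell(y)^{\otimes m}$, and the form
$\Tr(\xi\eta^\dagger)$ given by the polarisation is positive definite. The
same holds for maps between direct sums of tensor powers of~$H_1(y)$. The
elements of $\calE(y)$ that are integral for the Dieudonn\'e module and
for all $T_\ell(y)$ with $\ell\neq p$ form a lattice $\Lambda(y)$, on which
the form is integral. For $m=1$ it is $\End(y)$.

(b) Let $x\in\calA(\Qbar)$ have CM, with reduction~$y$, Mumford--Tate
torus $T$ and Hodge cocharacter~$\mu$. Through
$\End^0(x)\subset\End^0(y)$, this is a toric pair with weights $0$
and~$1$. By the main theorem of complex multiplication, the conjugates of
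$x$ over $L$ are the $t_u\cdot x$, equally distributed, and they reduce to
the $t_u\cdot y$. The torus $T$ acts on $\calE(y)$ by conjugation, and
$\Lambda(t_u\cdot y)=t_u\Lambda(y)t_u^{-1}$. By (H), the Hodge classes in
$\End(H_1(x,\Q)^{\otimes m})$ specialise to~$\calE(y)$. They span the
$\ell$-adic $T$-invariants, so by (a) their image is exactly
$\calE(y)^T$.

(c) Let $S'\subset\calA_{\Qbar}$ be a fixed special subvariety, with
generic Mumford--Tate group~$G'$. For $m$ large, $G'$ is the stabiliser
of finitely many integral Hodge classes $\tau_i$ in
$\End(H_1^{\otimes m})$. As $p$ is large, $G'$ is hyperspecial at~$p$.
Kisin \cite[\S\S1.3--1.4, Thm.~2.2.3]{Kisin} shows that the $\tau_i$ give
integral $\ell$-adic and crystalline tensors at every $\Fbar_p$-point of
the integral canonical model, and that this point is isogenous,
compatibly with the tensors, to the reduction of a special point. By (H)
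the tensors are therefore algebraic. So for every $y\in S'(\Fbar_p)$ there
are elements of $\Lambda(y)$, of bounded length, whose stabiliser in
$\GL(V_\ell(y))$ has dimension $\dim G'$.

We keep $x$, $y$ and $T$ as in~(b), and write $e(x)$ for the largest
ramification index above $p$ in the field of definition of~$x$.

\begin{Theorem}\label{thm:lift}
Suppose that $e(x)=o(p)$, and let $c$ be a constant. For all but a
proportion $o(1)$ of the conjugates $x'$ of $x$ over~$L$, with
reduction~$y'$, every element of $\Lambda(y')$ of length at most $c$ is
the specialisation of an integral Hodge class on~$x'$.
\end{Theorem}
\begin{proof}
Let $U_0$ be the largest $T$-stable subspace of $\calE(y)$ of bounded
discriminant, and $U$ its orthogonal complement. Let $\tau$ in
$\Lambda(t_u\cdot y)$ have length at most~$c$. Its projection to~$U$,
multiplied by $\disc U_0$, lies in $\Lambda(t_u\cdot y)$. By
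Lemma~\ref{lem:short} below, for all but a proportion $o(1)$ of the $u$
this forces $\tau\in U_0$. By Lemma~\ref{lem:padic} below, $\tau$ is then
a Hodge class that is integral for $T_p(x)=T_p(t_u\cdot x)$. At the other
primes it is integral by definition.
\end{proof}

\begin{Lemma}\label{lem:short}
Let $U\subset\calE(y)$ be $T$-stable, with no non-zero $T$-stable subspace
of bounded discriminant, and let $c$ be a constant. The proportion of $u$
for which $U\cap\Lambda(t_u\cdot y)$ has a non-zero element of length at
most $c$ is~$o(1)$.
\end{Lemma}
\begin{proof}
Take a counterexample $U$ of minimal dimension, and put
$\Lambda=U\cap\Lambda(y)$. Its discriminant $\Delta$ tends to infinity.
Let $U^\flat$ be the largest $T$-stable subspace of $U$ of
discriminant~$\Delta^{o(1)}$. Then $U^\flat\neq U$. By minimality, a
substantial proportion of the lattices have an element of length at most
$c$ outside~$U^\flat$.

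To apply Theorem~\ref{thm:descent} we need a group of small height in
which $\mu$ is minuscule. Take a fixed prime $\ell$ and a reduced basis
$\tau_1,\ldots,\tau_w$ of~$\Lambda$. Let $\End(H_1)$ act on
$\End(H_1^{\otimes m})$ as a Lie algebra, and consider the algebraic
correspondence
\[
\rho\colon\End(H_1)\to\End(H_1^{\otimes m})^w,\qquad
\xi\mapsto(\xi\cdot\tau_i)_i.
\]
It is integral in all realisations. It is obtained from the $\tau_i$ by a
fixed tensor operation, so its length is $\Delta^{O(1)}$. By (a),
$Q=\rho\rho^\dagger$ is semisimple, and its characteristic polynomial has
integer coefficients of size~$\Delta^{O(1)}$. Let $P$ be that polynomial
with the root $0$ removed. Then $QP(Q)=0$, so $P(Q)\rho=0$ by positivity.
Hence the image of $\rho$ is the kernel of~$P(Q)$. It follows that an
endomorphism $\varphi$ of $U\otimes\Q_\ell$ is induced by an element of
$\mathfrak{gl}(V_\ell(y))$ if and only if $P(Q)(\varphi\tau_i)_i=0$. This
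condition is defined over~$\Q$. There it defines the kernel of a positive
semidefinite form with integer coefficients of size~$\Delta^{O(1)}$.

Consider the subgroup of $\GL(V_\ell(y))$ that preserves
$U\otimes\Q_\ell$, the form on it, and $U^\flat\otimes\Q_\ell$. Let $I$ be
the product of the scalars with the identity component of its image in
$\GL(U\otimes\Q_\ell)$. By what we just saw, $I$ descends to an admissible
group over~$\Q$, of height $\Delta^{O(1)}$. It contains the toric pair
defined by $z\mapsto z\,\mathrm{Ad}\,\mu(z)$, whose torus is the product of
the scalars and the image of~$T$. This cocharacter is minuscule in~$I$,
because $\mu$ is minuscule in $\GL(V_\ell(y))$.

Let $\Omega\subset Y_I$ consist of the classes of the $h$ such that
$h\Lambda$ has an element of length at most $c$ outside~$U^\flat$. It is
substantial for the packet of this pair, since the norms from $L$ have
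bounded index in its ray class group. Let $M$ be a constant power
of~$\Delta$, at least $\Delta$ and $\hgt(I)$, and so large that in any
lattice $h\Lambda$ the stabiliser in $\go(U)$ of a subspace of
discriminant at most $\Delta$ has height at most~$M$.
Theorem~\ref{thm:descent} gives $H$, $h$ and~$T'$. We use the notation of
\S\ref{sec:tori} for $T'$ and~$h\Lambda$, with $D$ a constant power
of~$M$.

Let $X=(\log M)^C$ with $C$ a large constant, and let $U_j(u)$ be the span
of the elements of $t_uh\Lambda$ of length at most~$cX^j$. There are a
bounded $j$ and a substantial $B\subset\Cl$ on which
$U_j(u)=U_{j+1}(u)\not\subset U^\flat$. Apply Lemma~\ref{lem:loop} to~$B$.
For $C$ large we have $U_j(u_{i-1})\subset U_{j+1}(u_i)$, and the same
with the two indices exchanged. So all $U_j(u_i)$ are equal to one
space~$U'$. As $U_j(u_q)=\alpha U_j(u_0)$, this space is stable
under~$T'$. Its discriminant for $t_{u_0}h\Lambda$, hence for~$h\Lambda$,
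is $(\log M)^{O(1)}$. By property~3 of Theorem~\ref{thm:descent} it is
stable under~$H$. So it is stable under~$T$, and has discriminant
$\Delta^{o(1)}$ for~$\Lambda$. As $U'\not\subset U^\flat$, this contradicts
the definition of~$U^\flat$.
\end{proof}

\begin{Lemma}\label{lem:padic}
Suppose that $m\,e(x)<p-1$. Let $U\subset\calE(y)$ be $T$-stable, of
discriminant prime to~$p$. Then $T$ acts trivially on~$U$. Moreover, every
element of $U$ that is integral for the Dieudonn\'e module is a Hodge
class that is integral for~$T_p(x)$.
\end{Lemma}
\begin{proof}
We work with cohomology, by transposition. The point $x$ gives an abelian
scheme over the ring of integers $O$ of an extension of degree
$e\leq e(x)$ of the fraction field of $W=W(\Fbar_p)$. Let $\D$ be the
Dieudonn\'e module of~$y$. As $e<p-1$, the maximal ideal of $O$ has
divided powers. So $H^1_{\mathrm{dR}}(x/O)=\D\otimes_WO$, compatibly with
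endomorphisms.

Let $N=\End(\D^{\otimes m})\otimes O$, and let $N_1$ be the $O$-span of
$U\cap\Lambda(y)$. The form is perfect on~$N_1$, so
$N=N_1\oplus N_1^\perp$. After inverting~$p$, both summands are
$T$-stable and the Hodge filtration is split by~$\mu$. So the filtration
is compatible with this decomposition. As its steps are saturated, this
also holds over~$O$.

Choose a decomposition $\D=\D_0\oplus\D_1$ such that $\D_1$ lifts the Hodge
filtration of $\D/p\D$. Frobenius is multiplication by $p^i$ on~$\D_i$,
followed by a semilinear automorphism of~$\D$. The same description holds
for the induced grading of $\End(\D^{\otimes m})$. So the components of
negative degree of an integral Frobenius invariant element are divisible
by~$p$. Therefore $N_1$ is contained in $\Fil^0$ modulo the maximal ideal
of~$O$. By Nakayama's lemma $N_1=\Fil^0N_1$. So all weights of $\mu$ on $U$
have the same sign. As $\mu$ acts orthogonally they are zero, and $T$ acts
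trivially. By (b), $U$ consists of Hodge classes.

For the last assertion we use the Breuil--Kisin module $\mathfrak M$
of~$x$, see \cite[\S1.1]{Kisin}. It is free over $W[[v]]$, the cokernel of
its Frobenius $\phi$ is killed by an Eisenstein polynomial of degree~$e$,
and $\phi^*\mathfrak M/v\phi^*\mathfrak M=\D$. It is the value of a fully
faithful tensor functor on lattices in crystalline representations,
compatible with the crystalline comparison.

Let $\tau\in U$ be integral for~$\D$. Being Frobenius invariant and
in~$\Fil^0$, it is Galois invariant. Suppose that the least $a$ for which
$p^a\tau$ is integral for $T_p(x)$ is positive. Then $p^a\tau$ induces a
non-zero endomorphism of $\mathfrak M^{\otimes m}/p\mathfrak M^{\otimes m}$
that commutes with $\phi$ and vanishes modulo~$v$. Let $\Theta$ be its
matrix, of $v$-adic valuation $j\geq1$, and $\Psi$ the matrix of~$\phi$.
Then $\Theta=\Psi\phi(\Theta)\Psi^{-1}$, and $v^{em}\Psi^{-1}$ is integral.
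So $j\geq pj-em$, which contradicts $em<p-1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We prove the following more precise result.

\begin{Theorem}\label{thm:strict}
Assume {\rm(Z)} and {\rm(H)}. Let $S\subset\calA_{\Qbar}$ be a fixed
special subvariety, defined over a fixed number field~$E$. Let
$x\in S(\Qbar)$ have CM, with $e(x)=o(p)$, and suppose that $x$ lies in no
fixed proper special subvariety of~$S$. Then, for every closed
$Z\subsetneq S_\C$, the proportion of the conjugates of $x$ over $E$ that
reduce into $Z$ is~$o(1)$.
\end{Theorem}
\begin{proof}
We use induction on $\dim S$, the case of a point being empty. Suppose
that the proportion is substantial, and take $Z$ irreducible and of minimal
dimension with this property. The hypotheses pass to the conjugates of $x$
over~$E$. So, replacing $x$ by one of them, we may assume that the
proportion is substantial for the conjugates over~$EL$, and hence also
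over~$L$. In the same way we are free to enlarge~$E$.

Let $G$ be the generic Mumford--Tate group of~$S$. Consider, for fixed
$m$ and~$c$, the points of $S$ with an integral Hodge class in
$\End(H_1^{\otimes m})$, of length at most~$c$, that is not fixed by~$G$.
By \cite{CDK} they form a finite union of proper special subvarieties. So
$G$ fixes all integral Hodge classes of bounded length on all conjugates
of $x$ over~$E$.

We claim that $Z$ lies in no special subvariety $S'\subsetneq S$.
Otherwise, by fact (c) of \S\ref{sec:lift} and Theorem~\ref{thm:lift}, some
conjugate of $x$ over $E$ has integral Hodge classes of bounded length
whose stabiliser has dimension $\dim G'<\dim G$. But $G$ fixes these
classes.

Next we claim that the weakly special subvarieties of positive dimension
contained in $Z$ are dense in it. Otherwise, by the minimality of~$Z$, a
substantial proportion of the $t_u\cdot y$ lie in~$Z^\circ$.
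Theorem~\ref{thm:hecke} gives an algebra $R\subset\End^0(y)$ of bounded
discriminant that contains~$T$, and so is $T$-stable. By
Lemma~\ref{lem:padic} with $m=1$, $R$ is spanned by endomorphisms of $x$ of
bounded length. Hence $G$ commutes with~$R$, so $T$ is central in~$G$, and
$S$ is a point. This proves the claim.

There is a finite surjective morphism $\tilde S\to S$ of connected Shimura
varieties, where $\tilde S$ is a product indexed by the $\Q$-simple factors
of the adjoint group of~$G$. It extends to a finite morphism of models
over a fixed ring $O_E[1/N]$. So a lift $\tilde x$ of~$x$, and its
conjugates, have reductions. A substantial proportion of these lie on one
irreducible component $\tilde Z$ of the inverse image of~$Z$, and
$\tilde Z$ maps onto $Z$ by minimality. Thus $\tilde Z$ is Hodge generic
in $\tilde S$ and contains a dense set of weakly special subvarieties of
positive dimension. By Ullmo's theorem \cite[Thm.~4.1]{Ullmo}, whose
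Ax--Lindemann hypothesis is contained in~\cite{MPT}, such a subvariety is
of the form $S_1\times Z'$, for a decomposition $\tilde S=S_1\times S_2$
with $\dim S_1>0$. Here $Z'\neq S_2$.

Choose a fixed special point $o$ of~$S_1$. Let $\psi\colon\tilde S\to S$
send $(s_1,s_2)$ to the image of $(o,s_2)$. Enlarging $E$ and~$N$, we may
assume that $\psi$ extends to the models. Its image $S''$ is a special
subvariety of $\calA_{\Qbar}$ of dimension $\dim S_2<\dim S$. The point
$x''=\psi(\tilde x)$ has CM and lies in no fixed proper special subvariety
of~$S''$. It is defined over an extension of bounded degree of the field of
definition of~$x$, so $e(x'')=o(p)$. A substantial proportion of its
conjugates reduce into $\psi(\tilde Z)$, which is closed and of dimension
$\dim Z'<\dim S''$. This contradicts the induction hypothesis.
\end{proof}

\begin{prf}{Proof of Theorem~\ref{thm:uniform}}
Suppose that it fails for $g$ and~$d$. Enumerate the special subvarieties
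of~$A_{g,\Q}$. For each $n$ choose a counterexample $(p,V,s)$ for
$\delta=1/n$ and the first $n$ of them. Then $p\to\infty$. Lift $s$ to
$x\in\calA(\Qbar)$; then $e(x)=o(p)$. Let $S$ be a fixed special subvariety
of $\calA_{\Qbar}$, of minimal dimension, that contains~$x$. The inverse
image of $V$ has bounded degree, so it is a closed subset of~$\calA_\C$,
and it contains the reductions of all conjugates of~$x$. By
Theorem~\ref{thm:strict}, applied to each of the finitely many conjugates
of~$S$, it contains all of these. So for almost all $n$ the image of $S$
in $A_{g,\Q}$ contains~$s$, and its reduction at $p$ lies in~$V$. This is
a contradiction.
\end{prf}

\begin{prf}{Proof of Theorem~\ref{thm:main}}
Let $Z$ be the Zariski closure. It is defined by forms of some degree~$d$.
By Theorem~\ref{thm:uniform}, for all large $n$ there is an
$S\in\mathcal S$ that contains $s_n$ and has $S_{p_n}\subset Z$. If one $S$
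occurs for infinitely many~$n$, then $Z$ contains infinitely many fibres of
its closure, hence the whole closure. These closures contain all but
finitely many of the reductions~$(s_n)_{p_n}$.
\end{prf}

\section{A counterexample in $A_2$}

We prove Theorem~\ref{thm:counter}. The $j$-invariant of $E$ is
$2^67^3/9$. It is not an integer, so $E$ has no CM. By Elkies's
theorem~\cite{Elkies}, $E$ has infinitely many supersingular primes. Let
$p\geq5$ be one of them. The $2$-torsion of $E$ is rational, so $4$ divides
$\#E(\F_p)=p+1$, and $p$ is inert in~$\Z[i]$. Let $y=E_{\Fbar_p}^2$ with
the product polarisation, and let $i$ act by $(P,Q)\mapsto(-Q,P)$.

Let $X$ be the $p$-divisible group of~$E_{\Fbar_p}$, and choose $\iota$ in
$\End(X)$ with $\iota^2=-1$. The maps $P\mapsto(P,\mp\iota P)$ decompose
$X^2$, with its action of $\Z_p[i]$, as $(X,\iota)\times(X,-\iota)$. This
decomposition is orthogonal, and on each factor the polarisation is twice
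the standard one.

Let $\calX_0$ be the canonical lift of $(X,\iota)$. Let $\calX_1$ be its
quotient by a subgroup of order~$p$, over a finite extension
of~$W(\Fbar_p)$; this is a quasi-canonical lift in the sense of
Gross~\cite{Gross}. The special fibre of $\calX_1$ is the Frobenius twist
of $(X,\iota)$, on whose tangent space $i$ acts by the opposite scalar. So
it is isomorphic to $(X,-\iota)$, such pairs being classified by that
scalar. The endomorphism $p\iota$ of $\calX_0$ descends to~$\calX_1$. In
characteristic zero it acts by the same scalar on the tangent spaces of
$\calX_0$ and~$\calX_1$.

The polarisation of $X$ lifts to every deformation. So, by Serre--Tate
theory and Grothendieck's existence theorem, $\calX_0\times\calX_1$ comes
from a principally polarised abelian surface $x$ that lifts $y$ with its
action of~$\Z[pi]$. In characteristic zero, $\Q(i)$ acts on the tangent
space of $x$ by scalars. Hence $x$ has CM, with Mumford--Tate
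group~$\Q(i)^\times$. Let $s$ be the corresponding CM-point.

The conjugates of $x$ over $\Q(i)$ are the $u\cdot x$, with $u$ a finite
id\`ele of $\Q(i)$ that is trivial at~$p$. They reduce to~$u\cdot y$. As
$\Z[i]$ acts on $y$ and is principal, $u\cdot y$ is isomorphic to~$y$, with
its polarisation. Since $p$ is inert, a decomposition group at $p$ maps
onto $\Gal(\Q(i)/\Q)$. So the other conjugates of $x$ reduce to conjugates
of $y$ over~$\F_p$, that is, to~$y$. Hence $s_p$ is the single point~$y$.
The residue field of $s$ lies in the ring class field of $\Z[pi]$, which
has degree $(p+1)/2$ over~$\Q(i)$, so $e_p(s)\leq(p+1)/2$. This proves
Theorem~\ref{thm:counter}. The Zariski closure of all these reductions is
the closure of the point $E\times E$ of~$A_{2,\Q}$, which is not special.

\begin{Remark}\label{rem:last}
Hypothesis (H) enters only through facts (a), (b) and (c)
of~\S\ref{sec:lift}. For $g\leq3$, every Mumford--Tate group is the
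identity component of the centraliser in $\GSp_{2g}$ of the endomorphism
algebra~\cite{MZ}. One can then take $m=1$ and stabilisers
in~$\GSp_{2g}$. What is used of the three facts becomes classical, so (Z)
alone suffices.

Our method needs $p$ to be large in terms of the degree of the subvariety,
and it gives no value for~$\delta$. It does not describe the Zariski
closure of infinitely many reductions at one fixed prime.
\end{Remark}

\end{document}
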